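\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ti}{\tilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
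\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Band Edges of Coulomb Crystals]{Eigenvalues in Spectral Gaps, Wronskians
of Bloch Solutions, and the Band Edges of Coulomb Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every edge of a spectral gap of a three-dimensional periodic
Schr\"odinger operator with point nuclei is attained at only finitely many
quasimomenta. The lattice, the positions and charges of the nuclei, and the
integrable electron density are arbitrary.

As a consequence, the finiteness theorem of Rofe-Beketov has an analog for all such
crystals: a sufficiently fast decaying impurity produces only finitely many
eigenvalues in each gap. The proof continues a curve of Bloch solutions with
vanishing Wronskian to large complex quasimomenta, where it is obstructed by
scattering off the nuclei.
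\end{abstract}

\maketitle

\section{Introduction}

Let $H_0=-\Delta+V$ be a periodic Schr\"odinger operator and let $H_1=H_0+W$ with
a decaying $W$. A basic question is whether $H_1$ has finitely or infinitely many
eigenvalues in a given gap of the spectrum of $H_0$.

In one dimension the answer is known in great detail. Rofe-Beketov proved that
there are finitely many if $(1+|x|)W$ is integrable \cite{rb1} and later found the
critical constant for $W\sim cx^{-2}$ (\cite{rb5}, see also \cite{kms}). Kr\"uger
and Teschl \cite{kt} turned this into a comparison theory, in which the
eigenvalues are counted by weighted zeros of Wronskians. These criteria rest on the
fact that a gap edge is attained at a single quasimomentum.

In three dimensions the question is difficult even for compactly supported $W$.
The classical results, such as those of Birman \cite{bi}, \emph{assume} that the
edge is attained at finitely many quasimomenta. Something of this kind is needed.
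If an edge is attained along a curve, with nondegenerate transversal Hessian, then
an arbitrarily weak well of the right sign produces infinitely many eigenvalues
\cite{zel}. So one has to decide whether such curves exist.

They do not exist at the bottom of the spectrum \cite{ks}. Filonov and Kachkovskiy
\cite{fk} excluded them for all two-dimensional operators. They also showed that
curves do occur for discrete operators, and pointed out that their method is
specific to the plane. In higher dimensions, Tao and Yang \cite{ty} recently proved,
building on \cite{kr}, that the edges are isolated and nondegenerate for a residual
set of bounded potentials. Such a result does not decide the question for a given
crystal. We refer to \cite{ku} for further background.

The purpose of this paper is to exclude these curves for every three-dimensional
crystal with point nuclei (Theorem~\ref{thm:main}), and to deduce that the number of
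eigenvalues in each gap is finite (Theorem~\ref{thm:fin}). No genericity, symmetry
or smallness is assumed. We do not show that the edges are nondegenerate, and
consequently our decay rate for $W$ is not explicit. The last step of the proof uses
the Coulomb singularities, so arbitrary smooth potentials are not covered.

Let us describe the argument. At a gap edge the averaged Wronskian of Bloch
solutions vanishes. If this happens for infinitely many quasimomenta $k$, then it
happens on a complex analytic set $X$ which extends to infinity. There many Fourier
modes can resonate at once, and $X$ is not known explicitly. A maximum principle
produces points of $X$ at which only two modes matter (Section~\ref{sec:sel}). From
such a point we follow $X$ along a ray (Section~\ref{sec:ray}). If the two modes are
far apart, we arrive at a point where time reversal symmetry is violated. If they
are close, we arrive at a resonance with a third mode, at which the nuclei force $X$
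to branch off, and this turns out to be impossible (Section~\ref{sec:nuc}).

Several of these ideas have a history. Large complex quasimomenta were introduced by
Thomas \cite{th}, and analytic continuation of the edge condition is the basis of
\cite{fk}. Hill operators at infinity of the three-dimensional Fermi surface appear
in \cite{bkt}. The opening of double points into handles is familiar from two
dimensions \cite{kri}, \cite{fkt}. Sorting resonant modes by lattice subspaces is
standard in work on the Bethe--Sommerfeld conjecture, see \cite{pa}.

\section{Wronskians of Bloch solutions and the main result}

Let $\Gamma\subset\R^3$ be a lattice with dual lattice $\Lambda$. Points of
$\Lambda$ will be called \emph{modes}.

\begin{hypothesis}\label{hyp}
$V$ is real-valued and $\Gamma$-periodic, and on $\R^3/\Gamma$
$$
\Delta V=\sum_{j=1}^{N_0}Z_j\delta_{x_j}+\varrho,\qquad
N_0\ge1,\quad Z_j>0,\quad \varrho\in L^1(\R^3/\Gamma).
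$$
\end{hypothesis}

\noindent
Thus $V$ is the electrostatic potential of point nuclei and of an arbitrary
integrable neutralizing charge. Lattice sums of attractive Yukawa potentials are
included, and any real periodic $W^{2,1}$ function may be added. Shifting the energy,
we write $V=\sum v_me^{im\cdot x}$ with $v_0=0$. Then, with some $c_\Gamma>0$,
\be\label{vm}
v_m=-c_\Gamma|m|^{-2}\Big(\sum_jZ_je^{-im\cdot x_j}+o(1)\Big),\qquad |m|\to\infty.
\ee
In particular $V\in L^2_{loc}$, and $H_0$ is self-adjoint on $H^2(\R^3)$. Its fibers
are $H_0(k)=(-i\nabla+k)^2+V$ on $L^2(\R^3/\Gamma)$.

Fix $E\in\R$. The dot and cross products on $\C^3$ are taken bilinear. For
$k\in\C^3$ put
$$
K_m=k+m,\qquad h_m=K_m\cdot K_m-E,\qquad (A(k)\psi)_m=h_m\psi_m+(v*\psi)_m,
$$
so that $A(k)$ is $H_0(k)-E$ acting in $\ell^2(\Lambda)$. If $A\psi=0$ and
$A^T\chi=0$, then $u=\sum\psi_me^{iK_m\cdot x}$ and $\ti u=\sum\chi_me^{-iK_m\cdot x}$
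are Bloch solutions. The mean of $\ti u\nabla u-u\nabla\ti u$ equals $2i$ times
$$
\cW(\chi,\psi)=\sum_mK_m\chi_m\psi_m=\tfrac12\chi^T(\nabla_kA)\psi.
$$
Call $k\in\R^3$ \emph{critical} if $\ker A(k)\ne\{0\}$ and $\cW$ vanishes on
$\ker A(k)^T\times\ker A(k)$.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp}. For every $E\in\R$ there are only finitely many
critical $k\in\R^3/\Lambda$. In particular, if $E$ is an endpoint of a spectral gap
of $H_0$, then the set $\{k\in\R^3/\Lambda\,|\,E\in\sig(H_0(k))\}$ is finite.
\end{theorem}

\noindent
The second claim follows from the first by first order perturbation theory. If $\cW$
did not vanish on the eigenspace, some eigenvalue branch would cross $E$ with nonzero
slope and enter the gap. In the same way, band functions have only finitely many
critical points at each energy among the points where they are simple.

The proof will be completed in Section~\ref{sec:nuc}. It starts as follows.

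\begin{lemma}\label{lem:X}
Suppose there are infinitely many critical points. Then there are $n_0\ge1$ and a
nonempty closed analytic set $X\subset\C^3$ without isolated points, invariant under
$\Lambda$ and under $k\mapsto-\bar k$, with the following properties.
\begin{enumerate}
\item For each $k\in X$, $\cW$ vanishes on a product of $n_0$-dimensional subspaces
of $\ker A(k)^T$ and $\ker A(k)$.
\item No irreducible component of $X$ lies in the analytic set $\{\dim\ker A>n_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $k$, the compression of $A$ to the complement of a large finite set of
modes is invertible. Hence the kernels are those of a finite holomorphic matrix and
its transpose. By Remmert's proper mapping theorem \cite{ch}, applied to a product
of two Grassmannians, the set $X_{n_0}$ of all $k$ satisfying (1) is analytic. For
some $n_0$, infinitely many critical points in one cell have $\dim\ker A=n_0$. One
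of them lies on a component of $X_{n_0}$ of positive dimension. Let $X$ be the union
of all components of positive dimension which satisfy (2).
\end{proof}

\section{Applications}

Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

\begin{theorem}\label{thm:fin}
Assume Hypothesis~\ref{hyp} and let $(E_-,E_+)$ be a spectral gap of $H_0$. There is
a number $\beta>3$ such that
$$
\dim\Ran P_{(E_-,E_+)}(H_0+W)<\infty
$$
for every real $W$ with $\langle x\rangle^\beta W\in L^\infty(\R^3)$.
\end{theorem}

\begin{proof}
If $E_-=-\infty$, replace it by a number below both spectra. The dimension in
question is the negative index of $Q_1$, where
$Q_j(u)=\langle(H_j-E_-)u,(H_j-E_+)u\rangle$ on $H^2(\R^3)$. Note that $Q_0\ge0$.

By Theorem~\ref{thm:main}, $E_\pm$ are attained at finitely many points $k_i$. Near
$k_i$, let $e_j(k)$ be a real analytic orthonormal frame of the spectral subspace
for the eigenvalues issuing from $E_\pm$. On this subspace the determinant of
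$(H_0(k)-E_-)(H_0(k)-E_+)\ge0$ has an isolated zero at $k_i$. By the
{\L}ojasiewicz inequality \cite{lo}, this matrix is at least $c|k-k_i|^{2N}$ for
some $N$.

Let $a_j(k)$ be the coefficients of the Floquet transform of $u$ in this frame, and
let $\theta$ be a smooth cutoff equal to one near the $k_i$. Write $u=u'+u''$, where
$u'$ has transform $\theta\sum a_je_j$. Then
$$
\|u''\|_{H^2}^2+\sum\int|k-k_i|^{2N}|a_j|^2dk\le CQ_0(u),
$$
with integrals over small balls. We impose the finitely many conditions that all
moments of the $a_j$ of order less than $N$ vanish. Let $s>N+3/2$. For $f\in L^2$
the Floquet transform of $\langle x\rangle^{-s}f$ is $C^N$ in $k$. Pairing it with
$u'$ and $H_0u'$ and subtracting Taylor polynomials, we obtain
$$
\|\langle x\rangle^{-s}u\|+\|\langle x\rangle^{-s}H_0u\|\le CQ_0(u)^{1/2}.
$$
For $\beta=2s+1$ this gives
$Q_1(u)\ge Q_0(u)-CQ_0(u)^{1/2}\|\langle x\rangle^{-s-1}u\|$. By Rellich's theorem
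the last norm is compact relative to $Q_0^{1/2}$. Hence $Q_1\ge0$ on a subspace of
finite codimension.
\end{proof}

\noindent
For these $W$ the operator $|W|^{1/2}(H_0-i)^{-1}$ is Hilbert--Schmidt, so the
resolvent difference is trace class and Krein's spectral shift function exists.
Inside a gap it is a step function which jumps at the eigenvalues of $H_1$ (see
\cite[Sec.~8]{kt}). Thus we obtain

\begin{corollary}
Under the assumptions of Theorem~\ref{thm:fin}, the spectral shift function
$\xi(\lambda,H_1,H_0)$ is bounded on $(E_-,E_+)$ and constant near each edge.
\end{corollary}

\section{Resonant modes}\label{sec:res}

From now on $X$ is as in Lemma~\ref{lem:X}, and we look for a contradiction. Write
$$
k=p+iq,\qquad R=|q|,\qquad \ell=R^\eps,
$$
where $R$ is large and $\eps>0$ is a small absolute constant, chosen last. As usual,
$x\ls y$ means $x\le Cy$, and $x\asymp y$ means $x\ls y\ls x$. We write $x\preceq y$
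if $x\ls\ell^Cy$ with an exponent $C$ independent of $\eps$. So every fixed power of
$R$ dominates the losses in $\preceq$. Further, $\hat b=b/|b|$, and for
$b\in\Lambda\setminus\{0\}$ we denote by $b^\circ$ the shortest lattice vector in
the direction $\hat b$.

Put $g(m)=|m|^{-2}$ and $g(0)=0$. Until Section~\ref{sec:nuc} we only use that $V$
is real and that $|v|\ls g$. We have
\be\label{conv}
g(m-n)g(n-j)\le4g(m-j)\big(g(m-n)+g(n-j)\big),\qquad m\ne j.
\ee

Let $\delta_m$ be the distance from $p+m$ to the circle $\{x\cdot q=0,\ |x|=R\}$.
Taking real and imaginary parts shows $|h_m+E|\asymp\delta_m(R+\delta_m)$. Let $\cN$
be the set of modes with $\delta_m\le C_0$, for a large constant $C_0$. It has $O(R)$
elements, of which $O(\rho)$ lie in any ball of radius $\rho\ge1$. For $m\in\cN$ the
real and imaginary parts of $K_m$ are almost orthogonal. Hence, for real $b$ and $c$,
\be\label{cross}
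R|b\times c|\asymp|K_m\times(b\times c)|=|(K_m\cdot c)b-(K_m\cdot b)c|.
\ee
Note also that $2K_m\cdot b=h_{m+b}-h_m-|b|^2$. The influence of its neighbors on the
mode $m$ is measured by
$$
\om_m=\max_{b\in\Lambda\setminus\{0\}}\frac1{|b|^2+|b||h_{m+b}-h_m|},\qquad
T_m=\om_m+R^{-0.68}.
$$
A bounded change of $k$ changes $\om_m$ by a bounded factor. On $\cN$ we have
$R^{-1}\ls\om_m\ls1$.

\begin{definition}
A mode $m$ is \emph{almost resonant} if $|h_m|\preceq1$, \emph{resonant} if
$|h_m|<\ell$, and \emph{active} if $|h_m|<\min(\ell,\ell^4T_m)$. The set of resonant
modes is denoted by $\cR$.
\end{definition}

\begin{lemma}\label{lem:sum}
Uniformly in $n\in\Lambda$,
$$
\sum_{m\in\cN}g(m-n)\ls1,\qquad
\sum_{m\notin\cN}\frac{g(m-n)}{|h_m|}\ls\frac{\log R}R,\qquad
\sum_{m\in\cN}\om_m\ls\log^2R.
$$
\end{lemma}

\begin{proof}
The first bound is clear. For $1\le\delta\le\rho$, a ball of radius $\rho$ contains
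$O(\delta^2\min(\rho,R+\delta))$ modes with $\delta_m\le\delta$. So the sum of
$|h_m|^{-1}$ over its modes outside $\cN$ is $O(\min(\rho^2/R,\rho))$. Dyadic
summation gives the second bound.

Let $y\le cR$ with $c$ small. If $\om_m\ge1/y$, there is a $b$ with
$B=|b|\le\sqrt y$ and $|2K_m\cdot\hat b+B|\le y/B^2$. The imaginary part gives
$|\hat q\cdot b|\ls1$, which leaves $O(B^2)$ vectors $b$ in each dyadic range. The
real part confines $m$ to a slab of width $y/B^2$ which cuts the circle
transversally. Hence there are $O(y\log R)$ such $m$, and the third bound follows.
\end{proof}

Let $\Lambda^\times$ be the set of nonzero vectors $b\times c$ with $b,c\in\Lambda$.
It is contained in a lattice. We call $k$ \emph{Diophantine} if, for a fixed
$\gamma>0$,
\be\label{dio}
|\hat q\times\hat\nu|+R^{-1}\ge\gamma|\nu|^{-3-5\eps},\qquad\nu\in\Lambda^\times.
\ee
In this case
\be\label{D}
|\nu|^2(|q\times\nu|+|\nu|)\succeq R,\qquad\nu\in\Lambda^\times.
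\ee
Given a unit vector $\tau\in\C^3$ we put $F_m=K_m\cdot\tau$. We will use Cramer's rule
in the form
\be\label{cramer}
\big(K\cdot(b\times c)\big)\tau=(K\cdot\tau)\,b\times c+(b\cdot\tau)\,c\times K
+(c\cdot\tau)\,K\times b.
\ee

\begin{lemma}\label{lem:geo}
Let $k$ be Diophantine. Let $m$, $m+b$, $m+c$ be almost resonant and not collinear,
with shortest side $S=|b|$ and longest side $L=|c|$. Put $\nu=b\times c$.
\begin{enumerate}
\item $|\nu|\asymp SL^2/R$ and $|K_m\cdot\nu|\asymp R|\nu|$.
\item $L^2/R\ls L|\hat b\cdot\tau|+\max|F|$, the maximum being taken over the three
vertices. In particular $\max|F|\gs SL/R$.
\item $|d^\circ|^2L^5\succeq R^3$ for each side $d$. In particular
$L\succeq R^{3/7}$, and a ball of radius $\rho$ contains $\preceq1+\rho R^{-3/7}$
almost resonant modes.
\item At each vertex $\om\preceq L^{10/3}R^{-2}$. For any two almost resonant modes
$n$ and $n+d$,
\be\label{ompair}
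\om_n\preceq|d^\circ|^{-2}+|d|^{10/3}R^{-2}+|d|/R.
\ee
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{cross} we have $1\ls|\nu|\preceq L^3/R$, so $L\succeq R^{1/3}$. Moreover,
$2K_m\times\nu=|b|^2c-|c|^2b+O(\ell^CL)$. The main term is real and has length
$|b||c||b-c|\asymp SL^2$. Together with
$(K_m\cdot\nu)^2=(h_m+E)|\nu|^2-(K_m\times\nu)\cdot(K_m\times\nu)$ this gives (1).
Then \eqref{cramer} gives (2).

For (3) apply \eqref{D} to $\nu'=\nu|d^\circ|/|d|$, which satisfies
$|\nu'|\ls|d^\circ|L^2/R$ and $|q\times\nu'|\preceq L$. We obtain either the claim
or $|d^\circ|L^2\succeq R^{4/3}$, which also implies the claim. On a line, $h$ is a
monic quadratic polynomial in arclength. So a line contains $\preceq1$ almost
resonant modes, and the count follows.

For (4) let $b'$ realize $\om_n$. Write $B=|b'|$, $D=|d|$ and $\om_n^{-1}=B^2y$,
where $y\ge1$. If $b'\parallel d$, then $\om_n\le|d^\circ|^{-2}$. Otherwise
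$|b'\times d|\preceq BD(B+D+y)/R$ by \eqref{cross}, and
$|q\times(b'\times d)|\preceq BDy$. So \eqref{D} yields
$$
R^3\preceq B^3yD^3(B+D+y)^2\ls\om_n^{-3/2}D^5+\om_n^{-3}D^3.
$$
This is \eqref{ompair} without its first term. At a vertex of the triangle, one of
the two sides is not parallel to $b'$, and $L/R\preceq L^{10/3}R^{-2}$ by (3).
\end{proof}

Let $k$ be Diophantine and $j\in\cR$. The resonant modes $n$ within distance
$R^{2/5}$ of $j$ are collinear, so there are $O(\ell)$ of them, and each satisfies
$g(j-n)\ls\ell\om_n$. The sum of $g(j-n)$ over the other resonant modes is
$\preceq R^{-4/5}$. Hence
\be\label{small}
\sum_{n\in\cR\text{ not active}}\frac{g(j-n)}{|h_n|}\ls\ell^{-2},\qquad j\in\cR.
\ee
For $\psi\in\ell^2(\Lambda)$ and $U\subset\Lambda$ put $w=g*|\psi|$ and
$w_U=g*(1_U|\psi|)$.

\begin{lemma}\label{lem:apr}
Let $U\subset\cR$ and suppose $|h_m\psi_m|\ls w(m)$ for $m\notin U$. Then
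$w\ls w_\cR$ outside $\cR$. In particular $\cR\ne\emptyset$ if $\psi\ne0$.

If $k$ is Diophantine and $\psi$ vanishes at all active modes outside $U$, then
$w\ls w_U$ on $\cR\setminus U$ and
$\sum_{m\notin U}|\psi_m|\ls\ell^{-1}\sum_{m\in U}|\psi_m|$.
\end{lemma}

\begin{proof}
We have $w\le w_\cR+Gw$, where $Gf(m)=C\sum_{n\notin\cR}g(m-n)f(n)/|h_n|$. By
Lemma~\ref{lem:sum}, $G$ has norm $O(1/\ell)$ on bounded functions. By \eqref{conv},
$Gw_\cR\ls w_\cR/\ell$ outside $\cR$. Since $w$ is bounded, iteration gives the first
claim.

For $m\in\cR$ it follows that $w(m)\ls w_\cR(m)+e_m|\psi_m|$, where
$e_m=\sum_{n\notin\cR}g(m-n)^2/|h_n|$. Here $g(m-n)/|h_n|\ls\om_m$, so $e_m\ls T_m$
by Lemma~\ref{lem:sum}. For $m\notin U$ we thus have $e_m|\psi_m|\ls\ell^{-4}w(m)$,
and hence $w\ls w_\cR$ on $\cR\setminus U$. Now repeat the iteration on
$\cR\setminus U$, using \eqref{small}. Summation gives the last claim.
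\end{proof}

\section{A maximum principle}\label{sec:sel}

Write $L_\tau u=\sum\tau_i\bar\tau_j\,\partial_i\bar\partial_ju$ for the Levi form. If
the restriction of a real $C^2$ function $u$ to $X$ has a local maximum at $k$, then
$L_\tau u(k)\le0$ for some unit vector $\tau$. Indeed, otherwise $u$ would be
strictly plurisubharmonic near $k$, whereas $X$ contains a nonconstant holomorphic
disc through $k$. Taking $u=|q|^2$ shows that $R$ is unbounded on $X$.

\begin{definition}
A Diophantine point $k\in X$ is \emph{selected} if there is a unit vector
$\tau\in\C^3$ such that
\begin{gather}
\label{S}
|\hat b\cdot\tau|^2\le C|b|^{3+5\eps}|\hat q\cdot\hat b|^{1-\eps}+\ell^C/R,
\qquad b\in\Lambda,\quad0<|b|\le R^{0.33},\\
\label{P}
\sum_{m\in\cN}\frac{\om_m|F_m|^2}{R^{-2}+|h_m|^2}\preceq1.
\end{gather}
\end{definition}

\noindent
Everything we prove about selected points holds for any fixed choice of the constants
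in this definition. Introduce the convex function
$$
\Psi(q)=\sum_{b\in\Lambda\setminus\{0\}}\frac{|q\cdot\hat b|^{1+\eps}}{|b|^{3+\eps}}
+\sum_{\nu\in\Lambda^\times}\frac{|q\times\hat\nu|^{1+\eps}}{|\nu|^{3+\eps}}.
$$
It is Lipschitz on the unit sphere.

\begin{lemma}\label{lem:sel}
For every $k'\in X$ with $R'=|q'|$ large, there is a selected point $k$ with
$R'/2\le R\le2R'$ and $\Psi(\hat q)\ge\Psi(\hat q')-O(R^{-2})$.
\end{lemma}

\begin{proof}
Replace each $|y|^{1+\eps}$ in $\Psi$ by $(R'^{-6}+|y|^2)^{(1+\eps)/2}$. This gives a
smooth convex function $\Psi'=\Psi+O(R'^{-3})$. For $C$ large, the periodic function
$$
u=|q|^{-1-\eps}\Psi'(q)-C(|q|/R'-1)^2
$$
attains its maximum over $X\cap\{R'/2\le|q|\le2R'\}$ at a point $k^1$ with
$\big||q^1|/R'-1\big|\le1/4$. Put
\be\label{Phi}
\Phi(k)=(R')^{-5\eps}\sum_{\delta_m(k^1)\le2C_0}\om_m(k^1)
\big(R'^{-2}+|h_m(k)|^2\big)^\eps.
\ee
By Lemma~\ref{lem:sum}, $0\le\Phi\le\ell^{-2}$ on the unit ball about $k^1$. Hence
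$u+R'^{-2}(\Phi-|k-k^1|^2)$ attains its maximum over the part of $X$ in this ball at
an interior point $k$. For some unit vector $\tau$ we conclude
$$
R^{1-\eps}L_\tau\Psi'+L_\tau\Phi\ls1.
$$
All summands of $\Psi'$ and $\Phi$ are plurisubharmonic. Computing their Levi forms,
we obtain \eqref{P} and
$$
|\hat b\cdot\tau|^2\ls|b|^{3+\eps}(|\hat q\cdot\hat b|+R^{-4})^{1-\eps},\qquad
|\hat\nu\times\tau|^2\ls|\nu|^{3+\eps}(|\hat q\times\hat\nu|+R^{-4})^{1-\eps}.
$$
The first estimate gives \eqref{S}. Suppose \eqref{dio} fails with a small $\gamma$.
By the second estimate, $\tau$ is then close to a multiple of $\hat\nu$, and thus of
$\hat q$. So $|F_m|\gs R$ on $\cN$. But $\cR\ne\emptyset$ by Lemma~\ref{lem:apr}, and
$|F_m|\preceq R^{1/2}$ on $\cR$ by \eqref{P}.
\end{proof}

\begin{lemma}\label{lem:line}
Fix $N\ge4$. At a selected point, the modes with $|h_m|\le\ell^NT_m$ lie on one line.
If there are at least two of them, the direction $e$ of this line satisfies
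$|e\cdot\tau|\preceq R^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{P}, these modes satisfy
\be\label{Fm}
|F_m|\preceq\om_m^{1/2}+R^{-0.18}\preceq1.
\ee
Let two of them differ by $b$, and put $B=|b|$, $B_0=|b^\circ|$. If $B\ge R^{1/2}$,
the bound on $\hat b\cdot\tau$ follows at once. Otherwise \eqref{ompair} gives
\be\label{btau}
|b\cdot\tau|\preceq B_0^{-1}+B^{5/3}/R+R^{-0.18}.
\ee
This suffices if $B\ge R^{0.32}$ and $B_0\ge R^{1/4}$. In the remaining cases
$B_0\le R^{0.32}$ and
$$
B_0^3|q\cdot\hat b|\preceq\frac{B_0^3}B
\big(B_0^{-2}+B^{10/3}R^{-2}+B/R+R^{-0.68}\big)\ls1,
$$
so the bound follows from \eqref{S} for $b^\circ$.

Now suppose that three of the modes form a triangle, with shortest side $b$ and
longest side $c$, and put $L=|c|$. By Lemma~\ref{lem:geo}(2) we have
$L\preceq R^{1/2}$. By Lemma~\ref{lem:geo}(3), (4) and \eqref{Fm}, the vertices
satisfy $|h|\preceq R^{-1/3}$ and $|F|=o(L^2/R)$. Hence Lemma~\ref{lem:geo}(2) and
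\eqref{btau} give
$$
BL\ls R|b\cdot\tau|\preceq R/B_0+B^{5/3}+R^{0.82}.
$$
The middle term can be absorbed on the left, and it follows that
$B_0L\preceq R^{0.82}$. Then $\nu=b^\circ\times c$ satisfies
$|\nu|\asymp B_0L^2/R\preceq R^{0.32}$ and $|q\times\nu|\preceq R^{1/6}$. This
contradicts \eqref{D}.
\end{proof}

\section{Reduction to two modes}\label{sec:two}

Fix $b\in\Lambda\setminus\{0\}$ and put $B=|b|$, $e=\hat b$, $\cL=\Lambda\cap\R e$. In
orthonormal coordinates with third axis $e$, let
$$
t=k_1-ik_2,\quad\ti t=k_1+ik_2,\quad\kappa=k_3,\quad\mu=E-t\ti t,\quad
\zeta_m=m_1+im_2.
$$
Then
\be\label{hm}
h_m=(t+\bar\zeta_m)(\ti t+\zeta_m)+(\kappa+m_3)^2-E.
\ee
The compression $A^\cL$ of $A$ to $\cL$ depends only on $(\kappa,\mu)$. It is the Hill
operator $-d^2/dy^2+V_e-\mu$ with quasimomentum $\kappa$, where
$V_e(y)=\sum_{m\in\cL}v_me^{im_3y}$ is real and continuous.

We call $k$ \emph{regular} if it is Diophantine, $|h_0|+|h_b|\ls1$, and all active
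modes lie on $\cL$. Let $k$ be regular and put
$$
D_m=1+\dist(m,\{0,b\}),\qquad\vphi_m=1+D_m/B,\qquad r_m=|\zeta_m|.
$$
On $\cL$ we have $1+|h_m|\gs D_m^2$. Off $\cL$, by \eqref{cross},
\be\label{rm}
B^{-1}\ls r_m\ls(BD_m\vphi_m+|h_m|)/R.
\ee
If $m\notin\cL$ is almost resonant, then $r_m\asymp BD_m\vphi_m/R$ by
Lemma~\ref{lem:geo}(1). Define
$$
u_n=\frac1{D_n^2|h_n|},\qquad f(m)=D_m^{-2}+\sum_{n\in\cR\setminus\cL}g(m-n)u_n.
$$
Suppose $|\psi_m|\ls D_m^{-2}$ on $\cL$, and $|h_m\psi_m|\ls w(m)$ outside
$\cR\cap\cL$. Then Lemma~\ref{lem:apr} gives
\be\label{maj}
|h_m\psi_m|\ls w(m)\ls f(m),\qquad m\notin\cL.
\ee
The effect of the modes off $\cL$ is therefore measured by
$$
\sig(D)=\sum_{m\notin\cL,\ D_m\ge D}\frac{f(m)^2}{|h_m|},\qquad
\eta=\sum_{m\notin\cL}\frac{\vphi_mf(m)^2}{|h_m|^2},\qquad
\eta_0=\sum_{m\notin\cL}\frac{f(m)^2}{|h_m|^2}.
$$
We abbreviate $\sig=\sig(1)$.

\begin{lemma}\label{lem:off}
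At regular points the following estimates hold.
\begin{enumerate}
\item $\sig+\eta\ls1/\ell$.
\item If $D\ls R$, and either $D\ls B$ or $B^2D^5\succeq R^3$, then
$(1+D/B)\sig(D)\preceq D^{-2}+R^{-0.68}$.
\item If $B\le R^{0.41}$, then $\eta\preceq R^{-0.26}$ and
$\eta_0^{1/2}\preceq B^{3/5}R^{-0.434}$. If $B\le R^{1/3}$, then $\sig\preceq B/R$. If
$B\ls1$, then $\sig(R^{0.1})\preceq R^{-1.2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{small} and \eqref{conv} we have $\sum u_n\ls\ell^{-2}$, and
$f(m)\ls D_m^{-2}$ on $\cR\setminus\cL$. For $m\notin\cR$, the terms of $f(m)$ with
$D_n\notin[D_m/2,2D_m]$ add up to $O(D_m^{-2})$. For $n$ in a dyadic shell, the
estimates in the proof of Lemma~\ref{lem:apr} give
$$
\sum_{m\notin\cR}\frac1{|h_m|}\Big(\sum_ng(m-n)u_n\Big)^2
\ls\sum_n\big(T_nu_n^2+u_nf(n)\big)\ls\sum_n\frac{D_n^{-4}}{|h_n|}.
$$
Since $|h_m|\ge\ell>|h_n|$ here, the same holds with squared denominators. So we may
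replace $f(m)$ by $D_m^{-2}$ in all three sums, if we replace $D$ by $D/2$ in
$\sig(D)$. We distinguish three kinds of modes.

(a) Modes outside $\cN$ contribute $\preceq D^{-2}/R$ to $\sig(D)$ and
$\preceq R^{-2}$ to $\eta$, by Lemma~\ref{lem:sum}.

(b) Modes in $\cN\setminus\cR$ with $D_m\ge D$ contribute $O(D^{-3}/\ell)$ to $\sig$
and $\eta_0$, and $O(D^{-2}/\ell)$ to $\eta$. Moreover, \eqref{rm} shows that
$|h_m|\gs R/B$ when $D_m\le c\min(R/B^2,(R/B)^{1/2})$.

(c) Resonant modes contribute $O(\ell^{-2}D^{-2})$ to $\sig(D)$. Those with
$D_m\le\ell B$ contribute $O(\ell^{-3})$ to $\eta$. A shell $D_m\asymp D\ge B$
contains resonant modes only if $B^2D^5\succeq R^3$, and then $\preceq DR^{-3/7}$ of
them, each with $|h_m|\ge R^{-0.68}$. So it contributes
$$
\preceq D^{-3}R^{0.68-3/7}\text{ to }\sig,\qquad
\preceq D^{-3}R^{1.36-3/7}\text{ to }\eta_0,\qquad
\preceq\frac{R^{1.36-3/7}}{BD^2}\text{ to }\eta.
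$$
Here $BD^2\succeq R^{6/5}$. If $B\le R^{0.41}$, all resonant modes off $\cL$ lie in
such shells, by Lemma~\ref{lem:geo}(3).

Adding these contributions gives all claims.
\end{proof}

Two situations will occur. In both we use two functions $z=(z_1,z_2)$ of
$(\kappa,\mu)$, so that $(z,t)$ are coordinates, and a map $P:\C^2\to\ell^2(\cL)$ with
finitely supported columns.

A \emph{long node} is a vector $b$ with $B$ large. Here $z=(h_0,h_b)$, and $P$ is the
inclusion of the modes $0$ and $b$.

A \emph{short node} is a fixed $b=b^\circ$ together with a closed gap of the Hill
operator, that is, a real point $(\kappa_*,\mu_*)$ at which $A^\cL$ has a
two-dimensional kernel. On this kernel $-i\,d/dy$ has eigenvalues $\pm\lambda\ne0$.
Orthonormal eigenvectors $\phi_1,\phi_2$ correspond to two complex conjugate
solutions. These have a nonzero Wronskian, and hence no zeros. We put
$z_{1,2}=\mu_*-\mu\pm2\lambda(\kappa-\kappa_*)$ and choose $P$ with
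$P^*(\phi_1,\phi_2)=1$.

Below, $o(1)$ refers to $R\to\infty$, and for long nodes also to $B\to\infty$.

\begin{lemma}\label{lem:node}
Every sequence of selected points with $R\to\infty$ has a subsequence which, after
translation by modes, is regular and satisfies $z\to0$, either for long nodes with
$B\to\infty$ or for one fixed short node. Moreover, $|e\cdot\tau|\preceq R^{-1/2}$ and
$|F_0|+|F_b|\preceq1$.
\end{lemma}

\begin{proof}
Take unit vectors $\psi\in\ker A$ and $\chi\in\ker A^T$ with $\cW(\chi,\psi)=0$. Then
$|h_m\psi_m|+|h_m\chi_m|\ls1$. The set $U$ of active modes lies on a line, along which
$\sum(1+|h_m|)^{-1}\ls1$. By Lemma~\ref{lem:apr}, both vectors are bounded in $\ell^1$
and are $o(1)$ in $\ell^1$ outside $U$. On the line, $K_m\times e$ is a constant
vector of length $\asymp R$. So $\cW\times e=0$ gives $\sum_U\chi_m\psi_m=o(1)$. In
particular $U$ has at least two elements, and Lemma~\ref{lem:line} bounds
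$e\cdot\tau$. Translate so that $|\psi_m|$ is largest at $m=0$. Then $0\in U$,
$|h_0|\ls1$, and $h_{se}=h_0+s(s+2\kappa)$.

Suppose that $|\kappa|$ or the spacing of $\cL$ tends to infinity. Let $b$ be the
nonzero point of $\cL$ closest to $-2\kappa e$, and orient $e$ along $b$. On the rest
of $\cL\setminus\{0\}$ we have $|h|\to\infty$ uniformly, so $\psi$ and $\chi$
concentrate on $\{0,b\}$. Since $\chi_0\psi_0+\chi_b\psi_b\to0$, we get
$|\psi_b|+|\chi_b|\gs1$. Thus $b\in U$ and $|h_b|\ls1$, which forces $B\to\infty$. The
equations at $0$ and $b$ now give $h_0,h_b\to0$.

Otherwise we may assume that $\cL$ is fixed, with generator $b$, and that
$(\kappa,\mu)\to(\kappa_*,\mu_*)$. By \eqref{maj},
$\sum_{m\notin\cL}|m||\chi_m\psi_m|\ls\eta\to0$. Thus $\cW=0$ reads
$$
k\sum_m\chi_m\psi_m+e\sum_{m\in\cL}m_3\chi_m\psi_m=o(1).
$$
The cross product with $e$ shows that the first sum is $o(1/R)$, and then the second
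is $o(1)$. In the limit we obtain nonzero Floquet solutions $u$, $\ti u$ of the Hill
equation with reciprocal multipliers, such that $u\ti u$ has mean zero and their
Wronskian vanishes. So they are proportional, the multiplier is $\pm1$, and
$\kappa_*,\mu_*$ are real. As $u^2$ has mean zero, $u$ and $\bar u$ are independent.
This is a closed gap.

In both cases the bound on $F_0$ and $F_b$ follows from \eqref{Fm}.
\end{proof}

Fix a small $\delta>0$ and let $|z|\le\delta$. We define a $2\times2$ matrix $M(k)$ by
the bordered system
\be\label{gru}
A\psi=PM\xi,\qquad P^*\psi=\xi,\qquad\xi\in\C^2.
\ee
Let $\chi$ solve the transposed system $A^T\chi=\bar PM^T\xi'$, $P^T\chi=\xi'$.

For $A^\cL$ the system \eqref{gru} is uniformly well posed, and a bounded
inhomogeneity produces a solution which is $O(D_m^{-2})$. For long nodes this follows
from a Neumann series, and for short nodes by perturbation from $z=0$. The resulting
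holomorphic matrix satisfies $M^\cL(\bar z)=M^\cL(z)^*$. It equals $\diag z+o(1)$ for
long nodes and $\diag z+O(|z|^2)$ for short nodes.

At a regular point, \eqref{maj} shows that the part off $\cL$ of a unit solution of
\eqref{gru} has norm $O(\eta_0^{1/2})=o(1)$. This gives uniqueness, and thus
existence by the Fredholm alternative. For $|\xi|=1$, the solution differs on $\cL$
from that for $A^\cL$ by $O(\eta_0^{1/2}D_m^{-2})$. The kernels of $A$ and $M$
correspond to each other. For two regular points $k$ and $k'$ we have the Wronskian
identity
\be\label{wr}
\xi'^T(M(k)-M(k'))\xi=\sum_m\chi_m(k)\big(h_m(k)-h_m(k')\big)\psi_m(k').
\ee
All of this remains true if a set $I$ of modes off $\cL$ is deleted from $A$. Denote
the resulting objects by $M^I$ and $\psi^I$. For their existence and bounds, the modes
in $I$ may even be active, if they are omitted from $f$, $\sig$, $\eta$ and $\eta_0$.
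At regular points,
\be\label{del}
\xi'^T(M-M^I)\xi=\sum_{m\in I}\chi_m(v*\psi^I)_m.
\ee
Write $\partial_j=\partial/\partial z_j$, and assume from now on that $|t|\asymp R$.
By \eqref{hm},
\be\label{dh}
|\partial_jh_m|\ls\vphi_m,\qquad
|\partial_th_m|=2|k\cdot(e\times m)|/|t|\ls r_m.
\ee
So \eqref{maj}, \eqref{wr} and \eqref{del} imply
\be\label{MM}
\|M-M^\cL\|\ls\sig,\qquad\|\partial_jM-\partial_jM^\cL\|\ls\eta+\eta_0^{1/2}.
\ee
We set $a=(\eta+\eta_0^{1/2})\|M\|$.

\begin{lemma}\label{lem:M}
Let $k\in X$ be regular, with $|z|\le\delta$. Then $n_0=1$, $z=o(1)$, and $\det M$
vanishes at $k$ together with its gradient. All entries of $M$ except for one
off-diagonal entry are $o(\|M\|)$. Moreover,
$$
a\preceq\min(BR^{-1.23},R^{-0.68}).
$$
For a short node $|z|\preceq1/R$. For a long node the modes $0$ and $b$ are active.
\end{lemma}

\begin{proof}
By \eqref{wr}, $\cW(\chi,\psi)=0$ means $\xi'^T(\nabla M)\xi=0$. As $\partial_jM$ is
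close to the $j$th diagonal matrix unit, $n_0=2$ is impossible. For the same reason,
the unit null vectors $\xi,\xi'$ of $M,M^T$ are close to different coordinate axes.
So three entries of $M$, including the diagonal ones, are small compared with
$\|M\|\ls|z|+o(1)$. This forces $z=o(1)$, and then these entries are $o(\|M\|)$. Since
$\adj M$ is a multiple of $\xi\xi'^T$, we have $\nabla\det M=0$. For a long node, each
of the modes $0,b$ carries almost all of $\psi$ or of $\chi$, and so is active by
Lemma~\ref{lem:apr}.

Next, $M-M^*=2i\diag(\im z)+o(|\im z|)+O(\sig)$. The diagonal entries give
$|\im z|\ls\sig+o(\|M\|)$, and then the others give $\|M\|\ls\sig$. For a short node
it follows that $|z|\ls\sig\preceq1/R$. If $B\ge R^{1/3}$, then
$\cR\cap\cL=\{0,b\}$. Applying Lemma~\ref{lem:apr} with $U=\{0\}$ and with $U=\{b\}$
to the two columns of \eqref{gru} then gives $\|M\|\ls B^{-2}$. The bound on $a$ now
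follows from Lemma~\ref{lem:off}, in each of the ranges $B\le R^{1/3}$,
$R^{1/3}\le B\le R^{0.41}$ and $B\ge R^{0.41}$.
\end{proof}

\begin{lemma}\label{lem:lip}
Let $k,k'\in X$ be regular with $|z|,|z'|\le\delta$ and $|t-t'|\ls1$. For
$1\le D\le\infty$,
\be\label{lip}
|z-z'|+\|M-M'\|\ls a+\big(\eta B\min(D,R)+\sig\big)\frac{|t-t'|}R+\sig(D),
\ee
where on the right we take the larger of the values at $k$ and $k'$. For a short node
$|z-z'|\le R^{-1.1}$.

If $c\notin\cL$ is resonant at one of the two points, then
\be\label{bilip}
C^{-1}r_c|t-t'|-\ell^{C_1}\ti T_c\le|h_c-h'_c|\le Cr_c|t-t'|+\ell^{C_1}\ti T_c,
\ee
where $\ti T_c=T_c+D_cR^{-1.23}$ and $C_1\ge4$ is an absolute constant.
\end{lemma}

\begin{proof}
Delete the modes off $\cL$ with $D_m\ge D$. By \eqref{del} this changes $M$ by
$O(\sig(D))$. Apply \eqref{wr} to the truncated system, using \eqref{maj}, \eqref{dh},
and either \eqref{rm} or $r_m\le B\vphi_m$. This gives
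$$
M-M'=\diag(z-z')+o(|z-z'|)
+O\Big(\big(\eta B\min(D,R)+\sig\big)\frac{|t-t'|}R+\sig(D)\Big).
$$
By Lemma~\ref{lem:M} and \eqref{MM}, $\tr(\adj M\,\partial_jM^\cL)=O(a)$ at both
points. The matrices $\partial_jM^\cL$ are Lipschitz in $z$. Subtracting, we find that
the diagonal of $M-M'$ is $O(a)+o(\|M-M'\|+|z-z'|)$. This proves \eqref{lip}.

For a short node take $D=R^{0.1}$ and use Lemma~\ref{lem:off}(3). For \eqref{bilip}
take $D=D_c$. By Lemma~\ref{lem:geo}(3), Lemma~\ref{lem:off}(2) applies, and
$D_c^{-2}\preceq\om_c$. Hence
$\vphi_c|z-z'|\le o(r_c)|t-t'|+\ell^{C}\ti T_c$. Finally,
$|\partial_th_c|\asymp r_c$ by Lemma~\ref{lem:geo}(1), and this derivative varies only
by $O(r_c/R)$.
\end{proof}

\section{Continuation along rays}\label{sec:ray}

Let $k^0$ be a selected point as in Lemma~\ref{lem:node}, with coordinate $t_0$ and
$R_0=|q^0|$. Choose the orientation so that $|t|\ge|\ti t|$ at $k^0$. Let $\Sigma$ be
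the segment of the ray $\R_+t_0$ on which $\max(B/4,C)\le|t|\le100|t_0|$, with $C$
large. Let $G$ be the open $5$-neighborhood of $\Sigma$. For $t\in G$ and
$|z|\le\delta$ we have $t\ti t=-B^2/4+O(1)$, and therefore
\be\label{qt}
q_1-iq_2=\frac t{2i}\Big(1+\frac{B^2}{4|t|^2}\Big)+O(1/R),\qquad q_3=O(|z|/B).
\ee
In particular $q=R\hat q^0+O(1)$, so all these points are Diophantine, with a smaller
fixed $\gamma$.

Let $\Omega$ be the set of regular points of $X$ with $t\in G$ and $|z|\le\delta$. A
point of $\Omega$ is a \emph{boundary point for} $c\notin\cL$ if
$|h_c|=\min(\ell,\ell^4T_c)$ there. The estimates for resonant modes apply to such $c$
as well. Remove from $G$ the $t$-coordinates of all boundary points, and let $G_0$ be
the component of the remainder which contains $t_0$.

Over $G_0$ the set $\Omega$ is open in $X$, since $z=o(1)$ on it. The map $t$ is
proper there. Its fibers are compact analytic sets, hence finite. So
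$t:\Omega\cap t^{-1}(G_0)\to G_0$ is a finite branched covering, and in particular it
is onto.

\begin{lemma}\label{lem:ray}
$G_0$ meets every subsegment of $\Sigma$ of length one. It contains every connected
set of diameter at least $1/2$ which lies within distance $2$ of $\Sigma$ and over
which there is no boundary point.
\end{lemma}

\begin{proof}
Let $Y$ be the set of modes having a boundary point over a given disc of radius $10$.
They lie within a bounded distance of one circle. By \eqref{bilip}, the boundary
points for $c\in Y$ project into a disc of radius $O(\ell^{C_1}\ti T_c/r_c)$. We will
show
\be\label{rad}
\sum_{c\in Y}\frac{\ti T_c}{r_c}\ls\ell^{-C_1-1},
\ee
and, for the set $Y$ belonging to the unit disc about $t_0$,
\be\label{ang}
\sum_{c\in Y}\frac{\ti T_c}{|h_c(k^0)|}\ls\ell^{-C_1-1}.
\ee
By \eqref{rad}, most segments of length $8$ parallel or perpendicular to $\Sigma$ miss
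the small discs. They form a connected net of small mesh along $\Sigma$. By
\eqref{ang} and \eqref{bilip}, the small discs subtend a total angle $o(1)$ at $t_0$.
So $t_0$ is joined to the net, and the lemma follows.

\emph{Proof of \eqref{rad}.} Write $D=D_c$ and $L=D+B$. Then $L\succeq R^{3/7}$ and
$r_c\asymp DL/R$. Since $\sum_Y1/D_c\ls\log R$, the terms $R^{-0.68}+DR^{-1.23}$ in
$\ti T_c$ contribute $\preceq R^{-0.1}$. By Lemma~\ref{lem:sum}, the terms
$\om_c/r_c$ with $r_c\ge\ell^{C_1+2}$ are also acceptable.

The remaining modes have $DL\preceq R$. By \eqref{bilip} they are almost resonant at a
common point, so there are $\preceq R^{1/14}$ of them. Let $d=(c-j)^\circ$, where $j$
is the nearer of $0$ and $b$. By \eqref{ompair},
$$
T_c+T_j\preceq|d|^{-2}+\vartheta,\qquad
\vartheta=D^{10/3}R^{-2}+D/R+R^{-0.68}\preceq R^{-0.108}r_c.
$$
As $1/14<0.1$, only the modes with $|d|^{-2}\ge R^{-0.1}r_c$ remain.

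For these $|d|^3L\ls R^{1.1}$, so $|d|\le R^{0.23}$. Lemma~\ref{lem:geo}(3) gives
$L\succeq R^{0.508}$. Hence $D\le R^{1/2}$, $L\asymp B$, and the node is long. By
\eqref{cross}, two such vectors $d$ at the same $j$ have a cross product of length
$\preceq R^{0.46+0.5-1}$, so they are parallel. Thus there are $\preceq1$ such modes.
Fix one and put $\alpha=|e\times\hat d|\asymp r_c/D\asymp B/R$, so that
$R\alpha^2\succeq R^{0.016}$. At its boundary point $j$ is active, and therefore
$|q\cdot\hat d|\preceq|d|^{-3}$. By \eqref{qt} and $1/B\ls\alpha$,
$$
R|\hat q^0\cdot\hat d|\preceq|d|^{-3}+\alpha.
$$
In particular $e\times\hat d$ is almost parallel to $q^0$, so
$|k^0\cdot(e\times\hat d)|\gs R_0\alpha$. Now \eqref{cramer} at $k^0$ and
Lemma~\ref{lem:node} give $\alpha\ls|\hat d\cdot\tau|$. In \eqref{S} at $k^0$, the last
term is $o(\alpha^2)$, and the constant $C$ does not depend on $R_0$. So
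$R\alpha^2\preceq1+|d|^3\alpha$. Consequently
$|d|^{-2}/r_c\ls(|d|^3\alpha)^{-1}\preceq R^{-0.016}$, which proves \eqref{rad}.

\emph{Proof of \eqref{ang}.} All quantities are now taken at $k^0$. By \eqref{P} and
the Cauchy--Schwarz inequality, for every $Y'\subset Y$,
\be\label{cs}
\Big(\sum_{c\in Y'}\frac{\ti T_c}{|h_c|}\Big)^2\preceq
\sum_{c\in Y'}\frac{\om_c+R^{-0.36}+D_c^2R^{-1.46}}{|F_c|^2}.
\ee
First let $D_c\ge R^{0.55}$. We have $|k\cdot(e\times c)|\asymp Rr_c$ at the boundary
point, and hence at $k^0$. Apply \eqref{cramer} to $K_j$, $e$, $c-j$ and use
Lemma~\ref{lem:node}. This gives $|F_c|\gs r_c\gs D_c^2/R$. For these modes the right
side of \eqref{cs} is $\preceq R^{-0.01}$.

The other modes satisfy $\sum\ti T_c\ls\log^2R$, so those with
$|h_c|\ge\ell^{C_1+2}$ are acceptable. The rest are almost resonant. By
Lemma~\ref{lem:geo}(2), those with $|F_c|\le y$ lie in two balls of radius
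$O(\sqrt{yR})$, for any $y\ge R^{-1/7}$. So there are $\preceq y^{1/2}R^{1/14}$ of
them. Discard the $\preceq1$ modes with $|F_c|\le R^{-1/7}$. Then
$\sum|F_c|^{-2}\preceq R^{2/7}$, which settles the last two terms in \eqref{cs}.

The term $\om_c$ contributes $\preceq R^{-0.02}$ for $|F_c|\ge R^{0.01}$. The
remaining modes lie in two balls of radius $O(R^{0.505})$. If those in one ball are
collinear, there are $\preceq1$ of them and we discard them. Otherwise
Lemma~\ref{lem:geo}(4) gives $\om_c\preceq R^{-0.31}$, and $0.31>2/7$.

Finally, Lemma~\ref{lem:line} gives $\ti T_c/|h_c|\ls\ell^{-N}$ for each discarded
mode. Our bound on their number does not depend on $N$, so \eqref{ang} follows by
taking $N$ large.
\end{proof}

\begin{corollary}\label{cor:long}
Long nodes do not occur in Lemma~\ref{lem:node}.
\end{corollary}

\begin{proof}
Suppose they do, and let $k\in\Omega$ satisfy $|t|=|\ti t|$. The point $k'=-\bar k-b$
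lies in $X$. Since $V$ is real, $A(k')_{m,n}=\overline{A(k)_{b-m,b-n}}$. Thus $k'$ is
regular, and $M'$ arises from $\overline M$ by interchanging the two indices.
Moreover, $t'=-\overline{\ti t}$ and $t'\ti t'=\overline{t\ti t}$. As
$t\ti t=-B^2/4+O(1)$, we get
$$
|t-t'|\ls|\im(t\ti t)|/R\ls|z-z'|/R.
$$
Now \eqref{lip} with $D=\infty$ yields $\|M-M'\|=o(\|M\|)$. But by Lemma~\ref{lem:M}
the dominant entries of $M$ and $M'$ lie in opposite corners. Hence $M=0$, that is,
$\dim\ker A(k)=2$.

By Lemma~\ref{lem:ray}, each irreducible component of the covering over $G_0$ contains
points with $|t|<|\ti t|$ and points with $|t|>|\ti t|$. So it contains uncountably
many points with $|t|=|\ti t|$. Thus $\dim\ker A\ge2$ on a whole component of $X$.
Since $n_0=1$, this contradicts Lemma~\ref{lem:X}(2).
\end{proof}

\noindent
It follows that, up to translation, only finitely many short nodes occur for selected
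points with given constants. Otherwise a diagonal sequence would contradict
Lemma~\ref{lem:node} and Corollary~\ref{cor:long}. In particular, our estimates are
uniform over all selected points with $R$ large.

\section{Scattering off the nuclei}\label{sec:nuc}

It remains to exclude short nodes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: An extremal ray.}
Let $\Psi_*$ be the upper limit of $\Psi(\hat q)$ as $R\to\infty$ on $X$. Starting from
any point of $X$ with $R$ large, pass to a selected point by Lemma~\ref{lem:sel}. Then
pass, by Lemma~\ref{lem:ray}, to a point of $\Omega$ with $t\in\Sigma$ near $50t_0$.
By \eqref{qt} and $|z|\preceq1/R$, the second move changes $\hat q$ by
$\preceq R^{-2}$. Altogether $R$ has increased at least tenfold, while $\Psi(\hat q)$
has decreased by $\preceq R^{-2}$. Iterating, we find
\be\label{ext}
\Psi(\hat q)\le\Psi_*+O(\ell^CR^{-2})\qquad\text{on }X.
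\ee

Now take selected points with $R\to\infty$ and $\Psi(\hat q)\to\Psi_*$. We may assume
that they belong to one short node, and that $\hat q\to\mathbf u$. Then
$\mathbf u\perp e$, $\Psi(\mathbf u)=\Psi_*$, and
$|\mathbf u\times\hat\nu|\gs|\nu|^{-3-5\eps}$ on $\Lambda^\times$. Taking
$\nu=b\times m$ gives
\be\label{udio}
|\mathbf u\cdot m|\gs|m|^{-2-5\eps},\qquad m\notin\cL.
\ee
Rotate the coordinates about $e$ so that $t/|t|\to-1$. By \eqref{udio}, the lattice
$\Lambda_\perp=\{\zeta_m\}\subset\C$ contains no nonzero real number. Any bounded piece
of the negative axis is approximated by our segments $\Sigma$. So
Lemma~\ref{lem:ray} is available near this piece, if it is far enough out.

\emph{Step 2: Choice of a third mode.}
By Dirichlet's theorem there are arbitrarily large primitive
$\zeta_*=\zeta_{m_*}\in\Lambda_\perp$ with $\re\zeta_*>0$ and
$|\im\zeta_*|\ls1/|\zeta_*|$. The function
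$\phi(x)=\sum_{m\in\cL}\phi_{1,m}e^{im\cdot x}$ has no zeros and depends only on
$e^{ib\cdot x}$. Since all $Z_j>0$, the almost periodic sequence
$$
s(l)=\sum_jZ_j\phi(x_j)e^{-ilb\cdot x_j},\qquad l\in\Z,
$$
is not identically zero. So $|s(l)|\ge c_0>0$ on a set of integers with bounded gaps.

Let $N$ be a large absolute constant. By the pigeonhole principle there is a bounded
positive multiple $J$ of $\lceil|\zeta_*|^{N\eps}\rceil$ such that
$\sum_jZ_j|\phi(x_j)||e^{-iJm_*\cdot x_j}-1|\le c_0/2$. Choose $l$ with
$|s(l)|\ge c_0$ such that
$$
c=Jm_*+lb\quad\text{satisfies}\quad c_3=|\zeta_*|\sqrt{J(J+1/2)}+O(1).
$$
We will work near $t=-(2J+\frac12)|\zeta_*|$. There $R\asymp J|\zeta_*|\asymp|c|$ and
$\ell^{N/2}\le J\preceq1$. By \eqref{vm} and dominated convergence,
\be\label{alc}
\alpha_m:=|(v*\phi_1)_m|^2+|(v*\phi_2)_m|^2\quad\text{satisfies}\quad
\alpha_c\gs R^{-4}.
\ee
This is the only place where the nuclei are used.

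By Lemma~\ref{lem:ray} there is a regular point of $X$ with
$t=-(2J+\frac12)|\zeta_*|+O(1)$. Let $z^0$ be its $z$-coordinate. Then
$|z^0|\preceq1/R$. By Lemma~\ref{lem:lip}, all regular points of $X$ for this node at
bounded distance satisfy
\be\label{core}
|z-z^0|\le R^{-1.1}.
\ee
Let $t_m$ denote the large zero of $t\mapsto h_m(z^0,t)$. By \eqref{hm},
$t_c=-(2J+\frac12)|\zeta_*|+O(1)$ and $|\im(t_c\zeta_c)|\preceq1$, with an exponent
independent of $N$. Hence $|\im t_c|\preceq1/R$.

Passing to the next admissible $l$ changes $t_c$ by a number with real part of size
$\asymp1$ and imaginary part $o(1)$. Such numbers stay away from
$\overline{\Lambda_\perp}$. So we can also arrange that
\be\label{anti}
|t_c+\bar\zeta_m|\gs1\qquad\text{for all }m\in\Lambda.
\ee

\emph{Step 3: A contour around the resonance.}
Consider the region
$$
|\re(t-t_c)|\le1,\qquad|\im(t-t_c)|\le3/R,\qquad|z-z^0|\le R^{-1.05}.
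$$
For $|m|\ls R$ we have there
$$
\im h_m=\re(t\zeta_c)\im(\zeta_m/\zeta_c)+O(\ell^C),
$$
with $C$ independent of $N$. The first term has modulus $\gs J$ unless
$\zeta_m\in\Z\zeta_*$. So, for $N$ large, every $m\notin\cL$ with $|h_m|\le2\ell$
somewhere in the region has $\zeta_m=j\zeta_*$ for an integer $j$. Then
$m_3^2=j(2J+\frac12-j)|\zeta_*|^2+O(R)$. Hence $1\le j\le2J$ and $|m_3|\succeq R$, and
there are $\preceq1$ such modes.

These modes have $\om_m\le R^{-0.1}$. Otherwise $|K_m\cdot d|\ls R^{0.1}$ for some
nonzero $d\in\Lambda$ with $|d|\le R^{0.05}$. For $d\in\cL$ this contradicts
$|m_3|\succeq R$, and for $d\notin\cL$ it contradicts \eqref{udio}. Moreover,
\be\label{hlin}
h_m=\zeta_m(t-t_m)+O(R^{-0.05}).
\ee
So outside the discs $|t-t_m|\le R^{-1.02}$, all points of the region are regular and
none is a boundary point.

Choose a circle $\mathcal C$ about $t_c$, of radius between $1/R$ and $2/R$, at
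distance $\succeq1/R$ from these $t_m$. It is met by a horizontal segment of length
one which also misses the discs. By \eqref{core} and Lemma~\ref{lem:ray}, $X$ has
regular points over $\mathcal C$. Let $\Pi$ be the closed set on which $t$ lies inside
or on $\mathcal C$ and $|z-z^0|\le R^{-1.05}$.

\emph{Step 4: There is a point $k'\in X\cap\Pi$ with $|z-z^0|=R^{-1.05}$.}
Suppose not. Then $X\cap\Pi$ is a nonempty finite branched covering of the disc
bounded by $\mathcal C$.

Let $I$ consist of the modes off $\cL$ with $|h_m|\le2\ell$ at $(z^0,t_c)$. Take
$(\kappa,t)$ from a point of $\Pi$, and let $\mu$ vary in the disc
$|\mu-\mu_*|\le R^{-1/2}$. This changes $h_m$ only by $O(R^{-1/2})$ for $|m|\ls R$. No
mode outside $\cL\cup I$ is resonant, so $M^I$ is holomorphic, and by \eqref{MM}
$$
M^I=(\mu_*-\mu)1+O(\ell^C/R).
$$
Thus $\det M^I$ has two zeros in this $\mu$-disc. Their sum $s^I(\kappa,t)$ is
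holomorphic.

Now let $t\in\mathcal C$ and $m\in I$. Then $1\preceq|h_m|\preceq1$, and
$f(n)\preceq D_n^{-2}$ for all $n$. The modes $n\notin\cL\cup\{m\}$ within distance
$R^{0.04}$ of $m$ or of $0$ have $|h_n|\ge R^{0.04}$, by the bound on $\om_m$ and by
\eqref{rm}. So \eqref{conv}, \eqref{maj} and Lemma~\ref{lem:sum} show that the modes
off $\cL$ contribute $\preceq R^{-2.04}$ to $(v*\psi^I)_m$. On $\cL$, the two columns
of $\psi^I$ differ from $\phi_1,\phi_2$ by $O(R^{-0.4})$ in $\ell^1$, and
$g(m-\cdot)\preceq R^{-2}$. Hence the $j$th column satisfies
$$
(v*\psi^I)_m=(v*\phi_j)_m+O(\ell^CR^{-2.04}).
$$
In the same way, $-h_m\chi_m$ equals the complex conjugate of this, up to the same
error. So \eqref{del} and \eqref{hlin} give $\|M-M^I\|\preceq R^{-4}$ and
$$
\tr(M-M^I)=-\sum_{m\in I}\frac{\alpha_m}{\zeta_m(t-t_m)}+O(R^{-4.03}).
$$
By the argument principle, the sum of the two zeros of $\det M$ exceeds $s^I$ by
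$$
-\frac1{2\pi i}\oint_{|\mu-\mu_*|=R^{-1/2}}\log\det\big((M^I)^{-1}M\big)\,d\mu
=\tr(M-M^I)+O(R^{-4.03}).
$$
At a point of $X$, the value of $\mu$ is a double zero, by Lemma~\ref{lem:M}.
Therefore, on the part of $X\cap\Pi$ over $\mathcal C$,
$$
2\mu-s^I(\kappa,t)=-\sum_{m\in I}\frac{\alpha_m}{\zeta_m(t-t_m)}+O(R^{-4.03}).
$$
The average of the left side over the sheets is holomorphic inside $\mathcal C$.
Multiplying by $\zeta_c$ and integrating over $\mathcal C$, we get
$$
\sum_{m\in I,\ t_m\text{ inside }\mathcal C}\alpha_m\frac{\zeta_c}{\zeta_m}
=O(R^{-4.03}).
$$
All quotients $\zeta_c/\zeta_m$ are positive, so this contradicts \eqref{alc}.

\emph{Step 5: There is no such point.}
At $k'$ we have $|\hat q'-\mathbf u|\preceq R^{-2}$ by \eqref{qt}. So \eqref{ext} shows
that $\Psi(\hat q)\le\Psi(\hat q')+\ell^{C_2}R^{-2}$ on the part of $X$ in the ball
$|k-k'|\le\rho$. Here $\rho$ is a small constant, and from now on $R$ and $\ell$ are
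frozen at $k'$. Let $\Theta$ be any smooth plurisubharmonic function which is $o(1)$ on
this ball. Form $\Psi'$ and $\Phi$ as in the proof of Lemma~\ref{lem:sel}, with
$k^1=k'$, and maximize
$$
R^2\ell^{-C_2-2}|q|^{-1-\eps}\Psi'(q)+\Phi+\Theta-\rho^{-2}|k-k'|^2
$$
over the part of $X$ in the ball. The maximum is attained at an interior point $k$, and
\be\label{Theta}
\Theta(k)\ge\Theta(k')-O(\ell^{-2}).
\ee
As before, the Levi form gives \eqref{P} and
$|e\cdot\tau|^2\preceq(|\hat q\cdot e|+R^{-4})^{1-\eps}\preceq1/R$. This is \eqref{S}
for vectors in $\cL$. Since $q=R\mathbf u+O(1)$, the point $k$ is Diophantine, and
\eqref{S} holds trivially for all other vectors by \eqref{udio}. So $k$ is selected,
with constants independent of $\Theta$.

By Corollary~\ref{cor:long}, some translate $k+m$ is a regular point with $z=o(1)$ for
one of finitely many short nodes. The direction of this node is almost orthogonal to
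$q$, so it is $\pm e$ by \eqref{udio}. Then $(t+\bar\zeta_m)(\ti t+\zeta_m)=O(1)$, so
one of the two factors is $O(1/R)$. For small $\rho$, the first is excluded by
\eqref{anti}, and the second forces $m\in\cL$. Hence $\kappa=\kappa_*+o(1)$, and $\mu$
is within $o(1)$ of one of finitely many closed gaps of the same Hill operator. This
list does not depend on $\Theta$, and we include $\mu_*$ in it.

For each of these nodes which has a regular point of $X$ in the ball, fix one such
point, with coordinates $(\kappa_i,\mu_i)$. Now choose
$$
\Theta=\frac1\ell\sum_i\log\big(R^{-9}+|\kappa-\kappa_i|^2+|\mu-\mu_i|^2\big).
$$
Distinct closed gaps are a positive distance apart. So \eqref{core} and Step~4 give
$\ell\Theta(k')\ge-2.1\log R-O(1)$. On the other hand, by Lemma~\ref{lem:lip} the
coordinates $(\kappa,\mu)$ of $k$ are within $O(R^{-1.1})$ of some $(\kappa_i,\mu_i)$.
So $\ell\Theta(k)\le-2.2\log R+O(1)$. This contradicts \eqref{Theta} once $|\zeta_*|$
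is large enough.

Hence the set $X$ of Lemma~\ref{lem:X} does not exist, and the theorem is proved.
\end{proof}

\begin{thebibliography}{XXXX}
\bibitem{bkt} D. B\"attig, H. Kn\"orrer, and E. Trubowitz, {\em A directional
compactification of the complex Fermi surface}, Compositio Math. {\bf 79}, 205--229
(1991).
\bibitem{bi} M.Sh. Birman, {\em The discrete spectrum in gaps of the perturbed periodic
Schr\"odinger operator. II. Nonregular perturbations}, St. Petersburg Math. J. {\bf 9},
1073--1095 (1998).
\bibitem{ch} E.M. Chirka, {\em Complex Analytic Sets}, Kluwer, Dordrecht, 1989.
\bibitem{fkt} J. Feldman, H. Kn\"orrer, and E. Trubowitz, {\em Riemann Surfaces of
Infinite Genus}, Amer. Math. Soc., Providence, 2003.
\bibitem{fk} N. Filonov and I. Kachkovskiy, {\em On the structure of band edges of
2-dimensional periodic elliptic operators}, Acta Math. {\bf 221}, 59--80 (2018).
\bibitem{ks} W. Kirsch and B. Simon, {\em Comparison theorems for the gap of
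Schr\"odinger operators}, J. Funct. Anal. {\bf 75}, 396--410 (1987).
\bibitem{kr} F. Klopp and J. Ralston, {\em Endpoints of the spectrum of periodic
operators are generically simple}, Methods Appl. Anal. {\bf 7}, 459--463 (2000).
\bibitem{kri} I.M. Krichever, {\em Spectral theory of two-dimensional periodic operators
and its applications}, Russian Math. Surveys {\bf 44}:2, 145--225 (1989).
\bibitem{kt} H. Kr\"uger and G. Teschl, {\em Relative oscillation theory, weighted zeros
of the Wronskian, and the spectral shift function}, Comm. Math. Phys. {\bf 287},
613--640 (2009).
\bibitem{ku} P. Kuchment, {\em An overview of periodic elliptic operators}, Bull. Amer.
Math. Soc. {\bf 53}, 343--414 (2016).
\bibitem{lo} S. {\L}ojasiewicz, {\em Sur le probl\`eme de la division}, Studia Math.
{\bf 18}, 87--136 (1959).
\bibitem{pa} L. Parnovski, {\em Bethe--Sommerfeld conjecture}, Ann. Henri Poincar\'e
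{\bf 9}, 457--508 (2008).
\bibitem{rb1} F.S. Rofe-Beketov, {\em A test for the finiteness of the number of discrete
levels introduced into gaps of a continuous spectrum by perturbations of a periodic
potential}, Soviet Math. Dokl. {\bf 5}, 689--692 (1964).
\bibitem{rb5} F.S. Rofe-Beketov, {\em Kneser constants and effective masses for band
potentials}, Sov. Phys. Dokl. {\bf 29}, 391--393 (1984).
\bibitem{kms} K.M. Schmidt, {\em Critical coupling constants and eigenvalue asymptotics
of perturbed periodic Sturm--Liouville operators}, Comm. Math. Phys. {\bf 211}, 465--485
(2000).
\bibitem{ty} Z. Tao and M. Yang, {\em Band edges of periodic Schr\"odinger operators are
generically isolated and nondegenerate}, arXiv:2608.30189.
\bibitem{th} L.E. Thomas, {\em Time dependent approach to scattering from impurities in a
crystal}, Comm. Math. Phys. {\bf 33}, 335--343 (1973).
\bibitem{zel} L. Zelenko, {\em Virtual bound levels in a gap of the essential spectrum of
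the Schr\"odinger operator with a weakly perturbed periodic potential}, arXiv:1505.07381.
\end{thebibliography}

\end{document}
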